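# The exact order of the lattice point discrepancy of almost every convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every smooth, positively curved convex body in $\mathbb R^d$, the lattice point discrepancy of the dilate by $t$ has maximal order exactly $t^{(d-1)/2}(\log t)^{(d-1)/(2d)}$. In particular, Hardy's conjectured exponent $1/2$ holds for almost every such planar domain. For almost every ellipsoid we lower Schmidt's exponent $d/2$ to $\frac{d-1}2+\frac1{2d+2}$, and for almost every ellipse we obtain $3/5$.

## 1. Introduction

Let $d\ge2$. Let $\mathcal K$ be the set of convex bodies in $\mathbb R^d$ that contain the origin in their interior and have $C^\infty$ boundary of positive Gaussian curvature. Put
$$P_K(t)=\#(\mathbb Z^d\cap tK)-t^d|K|.$$
Hardy conjectured the bound
$$P_K(t)=O\big(t^{\frac{d-1}2+\varepsilon}\big)\quad\text{for all }\varepsilon>0\tag{1.1}$$
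for the disc, and it is conjectured for every planar $K\in\mathcal K$ [ISS]. It fails for balls when $d\ge4$, but Götze [Gö] conjectured it for almost every ellipsoid in every dimension.

### Previous results

See [IKKN, Sl] for surveys.

- **General bodies.** The best exponents are $131/208$ for $d=2$ (Huxley [Hu]), $231/158$ for $d=3$, and a number larger than $d-2$ for $d\ge4$ (J. Guo [Gu]).
- **Disc and ball.** For the disc, Wang [W], building on [CGZZ], recently reached $293/470=0.6234\ldots$. For the ball in $\mathbb R^3$ the best exponents exceed $1.30$ [BK].
- **Almost every ellipsoid.** Schmidt [Sc] proved $O(t^{d/2+\varepsilon})$ in 1960. For $d\ge4$ I know of no smaller exponent. Mean square bounds over families of ellipsoids [HIW, Hol, Ke] support (1.1), but they concern one value of $t$ at a time.
- **Lower bound.** Nowak [N] proved that every $K\in\mathcal K$ satisfies
$$\limsup_{t\to\infty}\frac{|P_K(t)|}{t^{\frac{d-1}2}(\log t)^{\frac{d-1}{2d}}}>0.\tag{1.2}$$

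To my knowledge, (1.1) was not known for a single $K\in\mathcal K$ in any dimension.

### New results

Identify $K$ with its support function $h(\xi)=\max_{x\in K}x\cdot\xi$. Functions on the sphere are always extended to be homogeneous of degree one. Then $\mathcal K$ is an open subset of $C^\infty(S^{d-1})$.

We use the standard notion of a null set in such a space [C, HSY]. A Borel set is *Haar null* if some Borel probability measure vanishes on all of its translates.

**Theorem 1.** *For every $d\ge2$, all $K\in\mathcal K$ outside a Haar null set satisfy*
$$P_K(t)=O_K\big(t^{\frac{d-1}2}(\log t)^{\frac{d-1}{2d}}\big).\tag{1.3}$$
*The same holds within the class of centrally symmetric bodies.*

Thus (1.2) is sharp, and it gives the exact maximal order for almost every body. Such bodies are dense in $\mathcal K$, since nonempty open sets are not Haar null. There is also a finite-dimensional version.

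**Theorem 2.** *For every $\varepsilon>0$ there is an even integer $r$ with the following property. Let $h_0\in C^\infty(S^{d-1})$. For Lebesgue almost every real form $R$ of degree $r$ such that $h_0+R|_{S^{d-1}}\in\mathcal K$, the corresponding body satisfies $P_K(t)=O(t^{(d-1)/2+\varepsilon})$.*

Consequently, suppose $h-h_0$ is a series of spherical harmonics with independent centred Gaussian coefficients whose variances are positive and rapidly decreasing. By conditioning, (1.1) holds almost surely on the event $h\in\mathcal K$. This gives real-analytic examples.

**Theorem 3.** *Let $\gamma_2=\frac1{10}$, and $\gamma_d=\frac1{2d+2}$ for $d\ge3$. For almost every positive definite form $Q$, the ellipsoid $K=\{Q\le1\}$ satisfies*
$$P_K(t)=O\big(t^{\frac{d-1}2+\gamma_d+\varepsilon}\big)\quad\text{for all }\varepsilon>0.$$

For $d=2,3,4$ the exponents are $3/5$, $9/8$ and $8/5$. Theorem 3 does not prove Götze's conjecture: it reduces Schmidt's excess $1/2$ to $\gamma_d$. None of the theorems applies to a prescribed body such as the disc.

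### Method

The starting point is an idea of Ryu [R] on Bochner–Riesz means. He embeds the degenerate phase $t|y|$ in the family $|Uy|$, with $U$ upper triangular, whose mixed Hessian has full rank. Orthogonality in $U$ and Sobolev embedding in $t$ then give a statement for almost every shape and *all* $t$.

The same phase governs lattice points in ellipsoids. Used directly, Ryu's idea gives a second moment (Lemma 8). The supremum over $t$ then costs $t^{1/2}$, which is the loss in Schmidt's bound.

We instead require nondegeneracy at $k$ points simultaneously, so that this cost is shared among $2k$ factors. Deformations by forms of degree $2k$ provide this (Lemma 6), and the Bourgain–Guth decomposition [BG] reduces matters to separated points. For ellipsoids only Ryu's triangular deformations are available, and we decouple in those coordinates.

## 2. Reduction to exponential sums

Write $e(x)=e^{2\pi ix}$. Throughout, $T$ and $N\ge1$ are powers of two, and $T$ is large. *Negligible* means $O_A(T^{-A})$ for every $A$.

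Let $A_N=\{n\in\mathbb Z^d:N\le|n|_\infty<2N\}$ and
$$X_{T,N}(h)=N^{-\frac{d+1}2}\sum_{\nu\in\mathbb Z^d}(1+|\nu|)^{-d-1}\sup_{T/2\le t\le4T}\Big|\sum_{n\in A_N}e\Big(\frac{\nu\cdot n}{10N}+th(n)\Big)\Big|.$$
Trivially,
$$X_{T,N}\lesssim N^{\frac{d-1}2}.\tag{2.1}$$

For $K\in\mathcal K$ and $|\xi|\ge1$, stationary phase [Hö, §7.7] gives
$$\widehat{1_K}(\xi)=a_+(\xi)e(-h(\xi))+a_-(\xi)e(h(-\xi)),\qquad|\partial^\gamma a_\pm(\xi)|\lesssim_{K,\gamma}|\xi|^{-\frac{d+1}2-|\gamma|}.\tag{2.2}$$
Suppose $|\partial^\gamma\Psi|\lesssim N^{-|\gamma|}$ on $\{N/2\le|\xi|_\infty\le4N\}$ for $|\gamma|\le d+1$. Cut $a_\pm(t\xi)\Psi(\xi)$ off smoothly to this region, and expand it in a Fourier series of period $10N$. This gives
$$\Big|\sum_{n\in A_N}t^d\,\widehat{1_K}(tn)\Psi(n)\Big|\lesssim_K T^{\frac{d-1}2}X_{T,N}\qquad(T/2\le t\le4T).\tag{2.3}$$

**Lemma 4.** *For $K\in\mathcal K$, $\eta>0$ and $T\le t\le2T$,*
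$$|P_K(t)|\lesssim_{K,\eta}T^{\frac{d-1}2}\Big(1+\sum_{N\le T^{(d-1)/2+\eta}}X_{T,N}\Big).$$

*Proof.* Let $\varphi_\delta$ be a smooth nonnegative mollifier supported in the ball of radius $\delta=T^{-(d-1)/2}$. Then
$$1_{(t-C\delta)K}*\varphi_\delta\le1_{tK}\le1_{(t+C\delta)K}*\varphi_\delta.$$
Apply Poisson summation to both bounds. The zero frequency gives $t^d|K|+O(T^{d-1}\delta)$. The frequencies $|n|>T^\eta/\delta$ are negligible. For the others use (2.3) with $\Psi=\widehat{\varphi_\delta}$. ∎

If $F$ is bounded with Fourier support in $[-Y,Y]$, where $Y\ge1$, then $F$ is reproduced by convolution with a Schwartz function at scale $1/Y$. Hence, for $p\ge1$ and any interval $I$ with $|I|\ge1$,
$$\sup_I|F|^p\lesssim_{p,A}Y\int_{I^*}|F|^p+|I|^{-A}\|F\|_\infty^p,\tag{2.4}$$
where $I^*$ is the $|I|/100$-neighbourhood of $I$.

Finally, write $n=(n_0,n')$ and $x(n)=n'/n_0$. For $\tau\subset[-1,1]^{d-1}$ and fixed coefficients $|c_n|\le1$, put
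$$\Omega_\tau=\{n\in\mathbb Z^d:N\le n_0<2N,\ x(n)\in\tau\},\qquad S_\tau=\sum_{n\in\Omega_\tau}c_ne(th(n)).$$
We omit $\tau$ when it is the whole cube. If $\tau$ has diameter $O(\rho)$, then
$$\#\Omega_\tau\lesssim N(1+N\rho)^{d-1}.\tag{2.5}$$
The set $A_N$ is covered by $2d$ images of $\Omega$ under signed permutations of the coordinates. By Minkowski's inequality, to bound a moment of $X_{T,N}$ it suffices to bound that of $N^{-(d+1)/2}\sup_t|S|$, uniformly in $(c_n)$.

## 3. Polynomial deformations

Let $R_r$ be the restriction to the sphere of a form of even degree $r$ with independent standard Gaussian coefficients. Let $\mathcal E_T$ be the event $\sup_{S^{d-1}}|h|\le\log T$.

**Proposition 5.** *For each $\theta\in(0,\frac14]$ there are an even $r$ and an $\eta>0$ with the following property. If $\sigma>0$, $h=h_0+\sigma R_r$ and $T^\theta\le N\le T^{(d-1)/2+\eta}$, then*
$$\mathbb E\,[1_{\mathcal E_T}X_{T,N}(h)]\lesssim_{\theta,\sigma}T^{-\eta},$$
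*uniformly in $h_0\in C^\infty(S^{d-1})$.*

On $\Omega$ the extension of $R_r$ equals $\lambda(n)f(x(n))$, where
$$\lambda(n)=n_0(1+|x(n)|^2)^{-(r-1)/2}\asymp N$$
and $f$ is a polynomial of degree at most $r$ with independent standard Gaussian coefficients. For a tuple $\mathbf n=(n^1,\dots,n^k)$ define the functional
$$\Lambda_{\mathbf n}(f)=\sum_{i=1}^k\lambda(n^i)f(x(n^i)).$$
Its norm is taken with respect to the Euclidean norm of the coefficients of $f$.

**Lemma 6.** *Let $2k\le r$, $0<\Delta\le1$ and $0<\rho\le1$. Let $\tau_1,\dots,\tau_k$ lie in a cube of side $2\rho$ and have mutual distances at least $\rho/L$. Let $\mathcal A\subset\prod_i\Omega_{\tau_i}$ satisfy $\|\Lambda_{\mathbf n}-\Lambda_{\mathbf m}\|\le\Delta$ for all $\mathbf n,\mathbf m\in\mathcal A$. Then $\#\mathcal A\lesssim_{r,L}\prod_{j=2}^kB_j$, where*
$$B_j=\big(1+\min\{N,\Delta\rho^{1-2j}\}\big)\big(1+\Delta\rho^{2-2j}\big)\big(1+\Delta\rho^{3-2j}\big)^{d-2}.$$

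*Proof.* We induct on $k$. Fix $\mathbf n\in\mathcal A$. For $\mathbf m\in\mathcal A$ put $x_i=x(n^i)$ and $y_i=x(m^i)$. We test $\Lambda_{\mathbf n}-\Lambda_{\mathbf m}$ on suitable polynomials.

If $k=1$, testing on $1$ and on the coordinates of $x-x_1$ gives $|\lambda(n^1)-\lambda(m^1)|+N|x_1-y_1|\lesssim\Delta$. Hence $|n^1-m^1|\lesssim1$, as required.

Let $k\ge2$. For each of the $2k-2$ entries $z$ of the list $x_2,y_2,\dots,x_k,y_k$, put
$$\ell_z(x)=\frac{(x-z)\cdot(y_1-z)}{|y_1-z|^2}.$$
Then $\ell_z(z)=0$ and $\ell_z(y_1)=1$. The coefficients of $\ell_z$ are $O(1/\rho)$, and $\ell_z=O(1)$ on the cube. Let $f_0=\prod_z\ell_z$.

Testing on $f_0(x)\,(x-x_1)\cdot\xi$, for unit vectors $\xi$, leaves only the term at $y_1$. Thus
$$N|y_1-x_1|\lesssim\Delta\rho^{2-2k}.\tag{3.1}$$
If $\xi\perp x_2-x_1$, the factor $\ell_{x_2}$ may be omitted, and
$$N|(y_1-x_1)\cdot\xi|\lesssim\Delta\rho^{3-2k}.\tag{3.2}$$
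Testing on $f_0$ gives $|\lambda(n^1)f_0(x_1)-\lambda(m^1)|\lesssim\Delta\rho^{2-2k}$. Since $f_0(x_1)=1+O(|x_1-y_1|/\rho)$, this and (3.1) yield
$$|m^1_0-n^1_0|\lesssim|\lambda(m^1)-\lambda(n^1)|+N|x_1-y_1|\lesssim\Delta\rho^{1-2k}.$$

So $m_0^1$ takes $O(1+\min\{N,\Delta\rho^{1-2k}\})$ values. For each of them, (3.1) and (3.2) place the integer vector $m_0^1y_1$ in a fixed rectangular box. This box has one side $O(\Delta\rho^{2-2k})$ and $d-2$ sides $O(\Delta\rho^{3-2k})$. A box with sides $l_i$, in any orientation, contains $O(\prod(1+l_i))$ integer points. Hence $m^1$ takes $O(B_k)$ values.

Once $m^1$ is fixed, the tuples $(m^2,\dots,m^k)$ satisfy the hypothesis with $k-1$ in place of $k$. ∎

With $T=N^\alpha$, $\rho=N^{-b}$ and $\Delta=2(\log T)/T$, we have $B_j\lesssim(\log T)^dN^{\beta_j}$, where
$$\beta_j=\min\{1,((2j-1)b-\alpha)_+\}+((2j-2)b-\alpha)_++(d-2)((2j-3)b-\alpha)_+.$$
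The saving obtained from $k$ separated cubes will be
$$\Gamma_k(\alpha,b)=(k-1)(1+(d-1)b)-\alpha-\sum_{j=2}^k\beta_j.$$

**Lemma 7.** *If $\alpha\ge\frac2{d-1}$ and $0\le b\le\frac12$, then $\Gamma_k(\alpha,b)>0$ for some $k\ge2$.*

*Proof.* If $b=0$, take $k>\alpha+1$. Otherwise take the least $k\ge2$ with $(2k-1)b>\alpha$. Then $\beta_j=0$ for $2\le j<k$.

Suppose $k\ge3$. Then $(2k-3)b\le\alpha$, so $\alpha+\beta_k\le2kb$. Since $1\ge2b$,
$$\Gamma_k\ge((k-1)(d+1)-2k)\,b.$$
This is positive unless $d=2$ and $k=3$. In that case $\alpha\ge2\ge4b$, so $\alpha+\beta_3\le5b$ and $\Gamma_3\ge b$.

Suppose $k=2$. Then $\alpha<3/2$, so $d\ge3$. If moreover $\alpha<2b$, then $\alpha<1$ and $d\ge4$. There are three cases.

- If $\alpha\ge2b$, then $\alpha+\beta_2\le3b$, so $\Gamma_2\ge1+(d-4)b>0$.
- If $b\le\alpha<2b$, then $\alpha+\beta_2\le1+2b$, so $\Gamma_2\ge(d-3)b>0$.
- If $\alpha<b$, then $\beta_2\le1+db-(d-1)\alpha$, so $\Gamma_2\ge(d-2)\alpha-b\ge\frac43-\frac12$. ∎

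*Proof of Proposition 5.* The functions $\Gamma_k$ are continuous. By Lemma 7 and compactness, there are $k_0$ and $\kappa\in(0,\frac1{4d})$ such that
$$\max_{2\le k\le k_0}\Gamma_k(\alpha,b)\ge\kappa\quad\text{for}\quad\tfrac2{d-1}-\kappa\le\alpha\le\tfrac1\theta,\quad0\le b\le\tfrac12+\kappa.\tag{3.3}$$
Take $r=2k_0$. If $\eta$ is small, then $\alpha=\log T/\log N$ lies in this range.

Let $L$ be a large fixed integer. Partition $[-1,1]^{d-1}$ into nested cubes of side $2L^{-j}$ at level $j$. Given a cube $\tau$ and $k\le k_0$, choose children $\tau_1,\dots,\tau_k$ successively. Each maximises $|S_{\tau_i}|$ among the children that neither equal nor touch an earlier choice. At most $3^{d-1}k_0$ children are excluded in this way, and every other child has $|S_{\tau'}|\le|S_{\tau_k}|$. Hence
$$|S_\tau|\le3^{d-1}k_0\max_{\tau'}|S_{\tau'}|+L^{d-1}\max_{\tau_1,\dots,\tau_k}\prod_{i=1}^k|S_{\tau_i}|^{1/k}.\tag{3.4}$$
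The first maximum is over children of $\tau$, and the second over pairwise non-touching children.

Iterate (3.4) down to the first level $J$ with $L^{-J}\le N^{-1/2-\kappa}$. At a level $j<J$, write $\rho=L^{-j}=N^{-b}$ and use a $k$ supplied by (3.3). By (2.5), the sums at level $J$ are $O(N^{(d+1)/2-\kappa})$. Thus
$$\sup_t|S|\lesssim(3^{d-1}k_0)^J\Big(N^{\frac{d+1}2-\kappa}+\sum_{j<J}M_j\Big),\qquad M_j=\max\sup_t\prod_{i=1}^k|S_{\tau_i}|^{1/k}.\tag{3.5}$$
The maximum is over the $O(\rho^{1-d})$ tuples arising at level $j$.

Fix such a tuple and $t\asymp T$, and expand $\prod_i|S_{\tau_i}|^2$. Whatever $h_0$ is, the term indexed by $(\mathbf n,\mathbf m)$ has expectation of modulus at most
$$\exp\big(-2\pi^2\sigma^2t^2\|\Lambda_{\mathbf n}-\Lambda_{\mathbf m}\|^2\big).$$
This is negligible unless $\|\Lambda_{\mathbf n}-\Lambda_{\mathbf m}\|\le(\log T)/T$. Lemma 6 and (2.5) therefore give
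$$\mathbb E\prod_i|S_{\tau_i}|^2\lesssim(\log T)^C(N^d\rho^{d-1})^kN^{\beta_2+\dots+\beta_k}.$$

On $\mathcal E_T$, the function $t\mapsto\prod_iS_{\tau_i}$ has frequencies $O(N\log T)$. Apply (2.4) on this event, take expectations and sum over tuples:
$$\mathbb E[1_{\mathcal E_T}M_j^{2k}]\lesssim(\log T)^C\rho^{1-d}\,NT\,(N^d\rho^{d-1})^kN^{\beta_2+\dots+\beta_k}=(\log T)^CN^{k(d+1)-\Gamma_k}.$$

Choose $L$ so large that $(3^{d-1}k_0)^J\lesssim N^{\kappa/(8k_0)}$. Then (3.3), (3.5) and Hölder's inequality give
$$\mathbb E[1_{\mathcal E_T}\sup_t|S|]\lesssim N^{\frac{d+1}2-\frac\kappa{4k_0}}.$$
Since $N\ge T^\theta$, the proposition follows. ∎

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* Assume $\varepsilon<1/4$, and apply Proposition 5 with $\theta=\varepsilon/d$ and $\sigma=1$. The sum of $1_{\mathcal E_T}X_{T,N}$ over all admissible $(T,N)$ has finite expectation, so it is almost surely finite. For each $h$, the event $\mathcal E_T$ holds for all large $T$.

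By (2.1), the scales $N<T^\theta$ contribute $O(T^\varepsilon)$. Lemma 4 now gives the bound almost surely on $\{h\in\mathcal K\}$. Gaussian and Lebesgue measure have the same null sets. ∎

*Proof of Theorem 1.* The set where (1.3) fails is Borel, since it suffices to test rational $t$. We construct a random even $g\in C^\infty(S^{d-1})$ such that, for every $h_0$, the function $h=h_0+g$ almost surely satisfies
$$\sum_{N\le T^{(d-1)/2+\eta_0}}X_{T,N}(h)=O\big((\log T)^{\frac{d-1}{2d}}\big).\tag{4.1}$$
Here $\eta_0$ is the value of $\eta$ in Proposition 5 for $\theta=\frac14$. By Lemma 4, the law of $g$ then vanishes on every translate of the exceptional set. Since $g$ is even, this also proves the symmetric case.

**Large $N$.** Let $g'=\sum_{r\text{ even}}\sigma_rR_r$. The $R_r$ are independent, and the $\sigma_r>0$ satisfy $\sigma_r\mathbb E\|R_r\|_{C^r}\le2^{-r}$. The series converges almost surely in $C^\infty$. Put
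$$Z_T(\theta,h)=1_{\mathcal E_T}\sum_{T^\theta\le N\le T^{(d-1)/2+\eta_0}}X_{T,N}(h).$$
Fix $\theta\le\frac14$. Apply Proposition 5, conditioning on all but one $R_r$, with parameter $\frac14$ for $N\ge T^{1/4}$ and parameter $\theta$ for the other $N$. This gives
$$\sup_{h_0}\mathbb E\,Z_T(\theta,h_0+g')\le(\log T)^{-2}\qquad(T\ge T_0(\theta)).\tag{4.2}$$
Hence there is a deterministic sequence $\theta_T\to0$ such that (4.2) holds with $\theta=\theta_T$ for all large $T$. Put $N_T=T^{\theta_T}$.

**Completing the construction.** Choose one vector from each pair $\pm v$ of primitive integer vectors with $|v|_\infty<2N_T$. The lines $\mathbb Rv$ make angles $\gtrsim N_T^{-2}$ with each other. So there are even functions $\phi_{T,v}$ on the sphere, with disjoint supports for fixed $T$, such that
$$\phi_{T,v}(v/|v|)=1,\qquad\|\phi_{T,v}\|_{C^s}\lesssim_sN_T^{2s}.$$
Let the $\zeta_{T,v}$ be uniform on $[-1,1]$, independent of each other and of $g'$. Set
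$$g''=\sum_TT^{-1/2}\sum_v\zeta_{T,v}\phi_{T,v},\qquad g=g'+g''.$$
The series converges in $C^\infty$ because $\theta_T\to0$.

Let $h=h_0+g$. Conditioning on $g''$ and summing (4.2) over powers of two shows that $\sum_TZ_T(\theta_T,h)<\infty$ almost surely. So the scales $N\ge N_T$ contribute $O(1)$ to (4.1).

**Small $N$.** Put $N_0=(\log T)^{1/d}$. By (2.1), the scales $N\le N_0$ contribute $O(N_0^{(d-1)/2})$, as required.

Let $N_0<N<N_T$. Fix $t$ and $\nu$, and condition on everything except $(\zeta_{T,v})_v$. The inner sum in $X_{T,N}$ equals $\sum_vY_v$, where $Y_v$ collects the terms with $n\in\mathbb Zv$. The $Y_v$ are independent. They satisfy $|Y_v|\le4N/|v|_\infty$ and vanish for $|v|_\infty\ge2N$.

Each $e(th(n))$ has mean $O(T^{-1/2})$, so $\sum_v|\mathbb EY_v|\lesssim N^dT^{-1/2}\lesssim1$. Moreover,
$$\sum_{|v|_\infty\le N_0}\frac N{|v|_\infty}\lesssim NN_0^{d-1},\qquad\sum_{N_0<|v|_\infty<2N}\frac{N^2}{|v|_\infty^2}\lesssim N^d\log\frac{2N}{N_0}.$$
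Apply Hoeffding's inequality to the second group of $v$. Outside an event of probability $O(T^{-4})$,
$$\Big|\sum_vY_v\Big|\lesssim NN_0^{d-1}+\Big(N^d\log\frac{2N}{N_0}\,\log T\Big)^{1/2}.\tag{4.3}$$

Take a union bound over $N$, over $\nu$ modulo $10N$, and over $t\in T^{-1}\mathbb Z\cap[T/2,4T]$. There are $O(T^3)$ cases. By Borel–Cantelli, almost surely (4.3) holds in all of them once $T$ is large. On $\mathcal E_T$ the $t$-derivative of the sum is $O(N^{d+1}\log T)=O(T)$, so (4.3) extends to all $t\in[T/2,4T]$. Therefore
$$X_{T,N}\lesssim N_0^{d-1}N^{-\frac{d-1}2}+N_0^{d/2}N^{-1/2}\Big(\log\frac{2N}{N_0}\Big)^{1/2}.$$
The sum over powers of two $N>N_0$ is $O(N_0^{(d-1)/2})$. This proves (4.1). ∎

## 5. Ellipsoids: low frequencies

Now $K=\{Q\le1\}$ and $h=\sqrt H$, where $H$ is the form dual to $Q$. The map $Q\mapsto H$ is a diffeomorphism. The letters $\mathcal C,\mathcal C'$ denote compact sets of positive definite forms, with Lebesgue measure. Fix a small $\varepsilon>0$. We write $A\lessapprox B$ for $A\lesssim_{\varepsilon,\mathcal C}T^{C\varepsilon}B$, where $C$ depends only on $d$.

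The next lemma is a discrete form of the orthogonality argument in [R, §3].

**Lemma 8.** *For $t\asymp T$, $\ \|S_\tau\|_{L^2(\mathcal C)}^2\lesssim\#\Omega_\tau$.*

*Proof.* The gradient of $2\sqrt{H(n)}$ in $H$ is $Z=n\otimes n/\sqrt{H(n)}$. With $x=x(n)$, its first row is $Z_{00}(1,x)$, where $Z_{00}\asymp N$. Also $n=Z_{00}\sqrt{H(1,x)}\,(1,x)$. So on $\Omega$ the vector $n$ is a Lipschitz function of $Z$.

Hence $\sqrt{H(n)}-\sqrt{H(m)}$ has gradient of size $\gtrsim|n-m|$, and all its derivatives in $H$ are $O(|n-m|)$. Insert a smooth cutoff in $H$ and expand the square. Integration by parts bounds each term by $O((1+|n-m|)^{-d-1})$. ∎

We use the following decoupling theorem.

**(D)** *Let $p=2d+2$, and let either $s=p$, or $d=2$ and $s=2$. Partition $[0,1]^{d-1}$ into cubes $\tau$ of side $1/L$. Let $f_\tau$ be Schwartz functions on $\mathbb R^{d-1}\times\mathrm{Sym}_{d-1}$ with Fourier support in the $L^{-2}$-neighbourhood of $\{(y,y\otimes y):y\in\tau\}$. Then*
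$$\Big\|\sum f_\tau\Big\|_p\lesssim_\varepsilon L^{(d-1)(\frac12-\frac1s)+\varepsilon}\Big(\sum\|f_\tau\|_p^s\Big)^{1/s}.$$

The case $s=2$ is due to Bourgain and Demeter [BD]. The case $s=p$ is the quadratic case of the theorem of S. Guo and R. Zhang [GZ] at the critical exponent; see [GZK] for the formulation with Fourier supports.

**Proposition 9.** *Let $p=2d+2$ and $N\le T^{1+\varepsilon}$. Then $\|X_{T,N}\|_{L^p(\mathcal C)}\lessapprox T^{1/p}$. If $d=2$, then also*
$$\|X_{T,N}\|_{L^6(\mathcal C)}\lessapprox T^{1/6}N^{-1/3}+N^{1/6}.$$

*Proof.* We iterate (D), in the spirit of [PS, BHS]. Fix $t\asymp T$ and let $L=\lceil T^\varepsilon\rceil$. At the cost of a factor $O(L^3)$, assume that $c_n=0$ unless $N_1\le n_0\le(1+L^{-3})N_1$, for some $N_1\asymp N$.

**One step.** Let $\tau=x_*+[0,\rho]^{d-1}$, where $\rho\le L^{-3}$ and $TN\rho^2\ge L^4$. For $n\in\Omega_\tau$ write
$$z=n'-n_0x_*=n_0\rho y,\qquad y\in[0,1]^{d-1}.$$
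Completing the square gives
$$H(n)=(u_0n_0+u\cdot z)^2+z^{\mathsf T}qz,\qquad u_0>0.$$
Here $(u_0,u,q)$ are smooth coordinates for $H$, with bounds on compact sets that are uniform in $x_*$.

For $w=(w',w'')\in\mathbb R^{d-1}\times\mathrm{Sym}_{d-1}$ with $|w|\le L^3$, let $H_w$ have coordinates
$$\Big(u_0,\ u+\frac{w'}{tN_1\rho},\ q+\frac{2u_0w''}{tN_1\rho^2}\Big).$$
For fixed $w$, the map $H\mapsto H_w$ preserves Lebesgue measure in these coordinates and moves points by $O(1/L)$.

Put $\varphi_n(w)=t\sqrt{H_w(n)}$. With $(u,q)$ now denoting the coordinates of $H_w$,
$$\nabla\varphi_n=\frac{n_0}{N_1}\Big(\frac{u_0+\rho\,u\cdot y}{J}\,y,\ \frac{u_0}{J}\,y\otimes y\Big),\qquad J=\big((u_0+\rho\,u\cdot y)^2+\rho^2y^{\mathsf T}qy\big)^{1/2}.$$
Both fractions with denominator $J$ equal $1+O(\rho)$, and all their derivatives in $(u,q)$ are $O(\rho)$. Each further $w$-derivative gains a factor $O(L^{-4})$. Hence
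$$\big|\partial^\gamma_w\big(\varphi_n(w)-w\cdot(y,y\otimes y)\big)\big|\lesssim_\gamma L^{-3|\gamma|}\qquad(|\gamma|\ge1).$$

Let $\chi$ be a smooth bump supported in the unit ball. By integration by parts, $\chi(w/L^3)e(\varphi_n(w))$ has Fourier support within $L^{-2}$ of $(y,y\otimes y)$, up to an error that is negligible in $L^p$.

Apply (D) to the functions $\chi(w/L^3)S_{\tau'}(H_w)$, where $\tau'$ runs over the subcubes of side $\rho/L$. Integrate the $p$-th power over $H$ in a compact neighbourhood of $\mathcal C$, using Minkowski's inequality when $s=2$. Up to a negligible error, we get
$$\|S_\tau\|_{L^p(\mathcal C)}\lesssim L^{(d-1)(\frac12-\frac1s)+\varepsilon}\Big(\sum_{\tau'}\|S_{\tau'}\|_{L^p(\mathcal C')}^s\Big)^{1/s}$$
for a slightly larger set $\mathcal C'$.

**Iteration.** Let $(TN)^{-1/2}\le\rho_*\le1$. Split into cubes of side $2L^{-4}$ by the triangle inequality. Then repeat the step as long as the side is at least $L^2\rho_*$. There are $O(1/\varepsilon)$ steps, and the final side lies between $L^{-4}\rho_*$ and $L^2\rho_*$. Summing over the final cubes,
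$$\|S\|_{L^p(\mathcal C)}\lessapprox\rho_*^{-(d-1)(\frac12-\frac1s)}\Big(\sum_\tau\|S_\tau\|_{L^p(\mathcal C')}^s\Big)^{1/s}+1.\tag{5.1}$$
Lemma 8 and the trivial bound give $\|S_\tau\|_p^p\lesssim(\#\Omega_\tau)^{p-1}$.

Take $s=p$ and $\rho_*=\max\{N^{-1},(TN)^{-1/2}\}$. Then $\#\Omega_\tau\lessapprox N$, so
$$\|S\|_p\lessapprox N^{(d-1)(\frac12-\frac1p)}\big(N^{p-2}N^d\big)^{1/p}=N^{\frac{d+1}2-\frac1p}.\tag{5.2}$$

If $d=2$, we may instead take $s=2$ and $\rho_*=(TN)^{-1/2}$. Points $n,m$ in the same $\Omega_\tau$ satisfy $|\det(n,m)|\lessapprox N^2\rho_*$. Given $n$ and this determinant, there are $O(\gcd(n))$ choices for $m$. Since $\sum_{n\in\Omega}\gcd(n)\lesssim N^2\log2N$, we get
$$\sum_\tau(\#\Omega_\tau)^2\lessapprox N^2(1+N^2\rho_*).$$
Also $\sum_\tau\#\Omega_\tau\lesssim N^2$. Hölder's inequality now gives
$$\|S\|_6\lessapprox\Big(\sum_\tau(\#\Omega_\tau)^{5/3}\Big)^{1/2}\lessapprox N(1+N^2\rho_*)^{1/3}.\tag{5.3}$$

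By (2.4), the supremum over $t$ costs a factor $(TN)^{1/p}$. Dividing by $N^{(d+1)/2}$, we obtain the two claims from (5.2) and (5.3). ∎

## 6. Ellipsoids: high frequencies

For $d\ge4$, Lemma 4 involves frequencies much larger than $T$. We treat these before Poisson summation, using that $Q(m)$ is linear in $Q$. We need the cone square function estimate of Guth, Wang and Zhang [GWZ].

**(S)** *Partition $[-1,1]$ into intervals $I$ of length comparable to $\delta$. Let $f_I$ on $\mathbb R^3$ have Fourier support in the $\delta^2$-neighbourhood of $\{a(1,2x,x^2):a\asymp1,\ x\in I\}$. Then*
$$\Big\|\sum f_I\Big\|_4\lesssim_\varepsilon\delta^{-\varepsilon}\Big\|\Big(\sum|f_I|^2\Big)^{1/2}\Big\|_4.$$

**Proposition 10.** *Let $W$ be a Schwartz function with $\widehat W$ supported in $\{\frac12\le|\xi|\le2\}$. For $1\le\mu\le T^{d+1}$ put*
$$G_\mu(u,Q)=\sum_{m\in\mathbb Z^d}W(\mu(u-Q(m))).$$
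*Then*
$$\Big\|\sup_{T^2/2\le u\le5T^2}|G_\mu(u,\cdot)|\Big\|_{L^4(\mathcal C)}\lessapprox T^{\frac{d-1}2}.$$

*Proof.* For $u\asymp T^2$, the terms outside a range $|m|\asymp T$ are negligible. By symmetry we keep only those with $m_0\asymp T$ and $x(m)\in[-1,1]^{d-1}$. We may also assume that $\widehat W$ is supported on one half-line.

Fix $u\asymp T^2$. Let $\psi$ be a smooth function, equal to $1$ on $\mathcal C$ and supported in a compact set $\mathcal C'$ of positive definite forms. With negligible error, $\psi$ can be replaced by a function with Fourier support in the ball of radius $T^\varepsilon$.

Fix $1\le j<d$, and freeze all entries of $Q$ except $Q_{00},Q_{0j},Q_{jj}$. The term indexed by $m$ then has frequencies $-\xi\mu m_0^2(1,2x_j,x_j^2)$, where $\xi\in\operatorname{supp}\widehat W$ and $x=x(m)$. After rescaling by $\mu T^2$, (S) applies to $\psi G_\mu$ with $\delta=T^{\varepsilon-1}$ and separates the terms according to $x_j$. It still applies if arbitrary signs are attached to the terms.

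Integrate over the frozen entries. Apply the resulting inequality for $j=1,\dots,d-1$ in turn, linearising each square function by random signs. Khintchine's inequality gives, up to a negligible error,
$$\|G_\mu\|_{L^4(\mathcal C)}^4\lessapprox\int_{\mathcal C'}\Big(\sum_\tau|G_{\mu,\tau}|^2\Big)^2dQ.$$
Here $G_{\mu,\tau}$ collects the terms with $x(m)$ in a cube $\tau$ of side comparable to $T^{\varepsilon-1}$.

If $x(m)\in\tau$ and $x_\tau$ is the centre of $\tau$, then $Q(m)=m_0^2Q(1,x_\tau)+O(T^{1+\varepsilon})$. So only $\lessapprox1$ values of $m_0$ give non-negligible terms, and each of them accounts for $\lessapprox1$ points. Hence $|G_{\mu,\tau}|\lessapprox1$. With $\Delta=T^\varepsilon/\mu$ we obtain, again up to a negligible error,
$$\|G_\mu\|_{L^4(\mathcal C)}^4\lessapprox\sum_{m,\tilde m}\big|\{Q\in\mathcal C':|Q(m)-u|\le\Delta,\ |Q(\tilde m)-u|\le\Delta\}\big|.$$

Use polar coordinates in $Q$. For each direction, the first condition confines the radius to an interval of length $O(\Delta/T^2)$. If $m\ne\tilde m$, the linear functional $Q(m)-Q(\tilde m)$ has norm comparable to $T|m-\tilde m|$. The two conditions then confine the direction to a set of measure $O(\Delta/(T|m-\tilde m|))$. Summing over $m$ and $\tilde m$ gives
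$$\|G_\mu\|_{L^4(\mathcal C)}^4\lessapprox\mu^{-1}T^{d-2}+\mu^{-2}T^{2d-4}.$$
By (2.4), the supremum over $u$ multiplies this by $O(\mu T^2)$. The result is $\lessapprox T^{2d-2}$. ∎

*Proof of Theorem 3.* By Markov's inequality and Borel–Cantelli, for almost every $Q$ the bounds of Propositions 9 and 10 hold pointwise for all large $T$ and all admissible powers of two $N$ and $\mu$. This costs one further factor $T^\varepsilon$. Fix such a $Q$.

**The case $d=2$.** For $N\le T^{1/2+\varepsilon}$, Proposition 9 and (2.1) give
$$X_{T,N}\lessapprox\min\{N^{1/2},T^{1/6}N^{-1/3}\}+N^{1/6}\lessapprox T^{1/10}.$$
Lemma 4 then gives $|P_K(t)|\lessapprox T^{3/5}$ for $T\le t\le2T$.

**The case $d\ge3$.** Put $D(u)=\#\{m:Q(m)\le u\}-|K|u_+^{d/2}$, so that $D(t^2)=P_K(t)$. Let $\phi$ be a real Schwartz function with $\widehat\phi=1$ on $[-1,1]$ and $\operatorname{supp}\widehat\phi\subset[-2,2]$. Write $\phi_\mu(u)=\mu\phi(\mu u)$ and $\mu_0=T^{d+1}$. We claim that, for $T^2\le u\le4T^2$,
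$$|D(u)|\le\sup_{|u'-u|\le1}|D*\phi_{\mu_0}(u')|+O(1).\tag{6.1}$$
Indeed, let $\psi$ be a smooth nonnegative mollifier at scale $T^{-d}$, supported in $[-T^{-d},T^{-d}]$. The counting function is monotone, so up to $O(1)$ the value $D(u)$ lies between the two values $D*\psi(u\pm T^{-d})$. Also $\psi-\psi*\phi_{\mu_0}$ is negligible in every Schwartz seminorm. This proves (6.1).

Now telescope $\phi_{\mu_0}=\phi+\sum_{2\le\mu\le\mu_0}(\phi_\mu-\phi_{\mu/2})$ over powers of two. The function $W(y)=\int_{-\infty}^y(\phi-\phi_{1/2})$ satisfies the hypothesis of Proposition 10. All moments of $\phi-\phi_{1/2}$ vanish, so the volume term contributes $O(1)$:
$$D*(\phi_\mu-\phi_{\mu/2})(u')=G_\mu(u',Q)+O(1).$$
These terms total $\lessapprox T^{(d-1)/2}$.

It remains to bound $D*\phi(u')$. Let $\chi$ be smooth, supported in $[\frac12,4]$ and equal to $1$ on $[\frac34,3]$. Put $\omega(t)=2t\,\phi(u'-t^2)\chi(t/T)$, so that $\|\omega^{(j)}\|_1\lesssim_jT^j$. Poisson summation for the smooth function $\int1_{tK}\,\omega(t)\,dt$ gives
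$$D*\phi(u')=\int P_K(t)\omega(t)\,dt+O(1)=\sum_{n\ne0}\int t^d\,\widehat{1_K}(tn)\,\omega(t)\,dt+O(1).$$
By (2.2) and integration by parts in $t$, the terms with $|n|>T^{1+\varepsilon}$ are negligible. By (2.3) and Proposition 9, the others total
$$\lesssim T^{\frac{d-1}2}\sum_{N\le T^{1+\varepsilon}}X_{T,N}\lessapprox T^{\frac{d-1}2+\frac1{2d+2}}.$$

In both cases, let $\varepsilon\to0$ along a sequence and exhaust the positive definite forms by compact sets. ∎
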